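\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{thmi}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ta}{\mathfrak t}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathcal R}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}

\title[Cotangent bundles of Shafarevich varieties]{Linear representations of K\"ahler groups: Generic ampleness of the cotangent bundle and Shimura varieties}
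\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Shafarevich variety of a torsion-free Zariski dense representation of a K\"ahler group in a simple group is known to be of general type. We prove that its cotangent bundle is ample modulo a proper subvariety, unless the representation comes from a Shimura variety of rank at least two. In the exceptional case the rank is at most $\frac32d-1$, where $d$ is the dimension of the Shafarevich variety, and this bound is optimal. A structure theorem for semisimple groups follows.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Non-abelian Hodge theory \cite{Co88,S92} and its non-archimedean counterpart \cite{GS92} turn linear representations of K\"ahler groups into positivity properties. Following Mok \cite{Mok92} and Zuo \cite{Z96}, Campana, Claudon and Eyssidieux proved that if $\rho$ is Zariski dense in a semisimple group and has torsion-free image, then its Shafarevich variety $Sh_\rho(X)$ exists and is projective of general type \cite[Th\'eor\`eme 1]{CCE15}. Cadorel, Deng and Yamanoi, extending \cite{Y10}, showed that it is pseudo Picard hyperbolic and that all its subvarieties outside a proper closed subset are of general type \cite[Theorem A]{CDY}. As for the cotangent bundle $\Omega^1$, a non-rigid representation gives a nonzero symmetric differential \cite{Ar02}, and a generically immersive period map makes $\mathcal O(1)$ big on $\PP(\Omega^1)$, by Brunebarbe, Klingler and Totaro \cite{BKT13}. See \cite{Rap26} for higher exterior powers.

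We study a much stronger property. Let $Y$ be a smooth projective variety and $A$ an ample line bundle. We call $\Omega^1_Y$ \emph{generically ample} if there is a nonempty Zariski open set $Y^\circ$ such that every nonzero tangent vector at a point of $Y^\circ$ has nonzero value under some section of $S^a\Omega^1_Y\otimes A^{-b}$, with $a,b>0$. This is bigness in the sense of Viehweg \cite{BKK15}. Unlike the bigness of $\mathcal O(1)$, it passes to quotient sheaves: thus $K_Y$ is big, and so is the canonical sheaf of every foliation of positive rank. It fails for a product of two curves. It also fails for compact quotients of bounded symmetric domains of rank at least two, by Mok's study of characteristic bundles \cite{Mok89}. Our main result is that, for a simple group, these domains are the only source of failure.

\begin{thmi}\label{t1}
Let $X$ be a compact K\"ahler manifold, $G$ an adjoint simple complex algebraic group and $\rho:\pi_1(X)\to G$ a Zariski dense representation with torsion-free image. Put $d=\dim Sh_\rho(X)$. At least one of the following holds.
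\begin{enumerate}[(a)]
\item The smooth models of $Sh_\rho(X)$ have generically ample cotangent bundle.
\item There are a totally real number field $k$, a $k$-form $\mathbf G$ of $G$ and an arithmetic group $\Lambda\subset\mathbf G(k)$ containing the image of $\rho$, with the following properties. The symmetric space $B$ of $\mathbf G(k\otimes\RR)$ is a bounded symmetric domain with
$$2\le \rk B\le \tfrac32\,d-1,$$
there is a $\rho$-equivariant holomorphic map $\widetilde X\to B$, and $sh_\rho$ is the Stein factorization of the induced map $X\to\Lambda\backslash B$.
\end{enumerate}
For every $d\ge2$ there is an example where (a) fails and $\rk B=\lfloor\frac32d-1\rfloor$.
\end{thmi}

Under the hypotheses of \cite[Th\'eor\`eme 1]{CCE15} this gives the following description.

\begin{thmi}\label{t2}
Let $X$ be a compact K\"ahler manifold and $\rho$ a Zariski dense representation of $\pi_1(X)$ in a semisimple complex group. After replacing $X$ by a finite \'etale cover, $Sh_\rho(X)$ has a finite morphism to a product in which each factor is either a normal projective variety whose smooth models have generically ample cotangent bundle, or an irreducible arithmetic quotient of a bounded symmetric domain of rank at least two.
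\end{thmi}

In low dimension the exceptional varieties dominate the Shimura variety.

\begin{thmi}\label{t3}
In Theorem \ref{t1}, suppose that $d\le3$ and that (a) fails. Then $B$ is the bidisc, the tridisc or the Siegel space of genus two, $\Lambda\backslash B$ is compact, and $Sh_\rho(X)\to\Lambda\backslash B$ is finite and surjective.
\end{thmi}

The proofs rest on a compactness criterion for the leaves of the kernel of an equivariant real-analytic map (Theorem \ref{leaves}): either many leaves are compact, or the image of the map has infinitesimal symmetries. For a non-nilpotent Higgs field $\theta$, we apply it to a spectral projector, viewed in the two flat bundles attached to $\theta$ and $2\theta$. No symmetry is then possible. For a variation of Hodge structure, a symmetry forces the period domain to be Hermitian symmetric.

Section 2 collects definitions and known facts. Section 3 proves the criterion. Its first step adapts the jet argument from Gromov's theory of rigid transformation groups \cite{Gr88}. Section 4 treats non-nilpotent Higgs fields. Section 5 reduces the remaining case to a variation of Hodge structure with discrete monodromy, using the counting argument of Esnault and Groechenig \cite{EG18}. Section 6 treats that case. The use of null directions of the curvature there goes back to Mok \cite{Mok89}. Section 7 proves Theorems \ref{t1}--\ref{t3}.

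\medskip
\noindent\textbf{Remark.} The two alternatives of Theorem \ref{t1} are not exclusive. We do not determine exactly which varieties mapping to $\Lambda\backslash B$ satisfy (a). Theorem \ref{main} gives finer necessary conditions for (a) to fail.

\section{Big representations and generic ampleness}

From now on a \emph{simple group} is a connected adjoint simple complex algebraic group. We denote by $Y$ a connected smooth projective variety of dimension $d\ge1$, and by $A$ an ample line bundle on it. We identify a vector $u$ of type $(1,0)$ with the real vector $u+\bar u$. For real-analytic objects, \emph{generic} means outside a nowhere dense real-analytic subset.

\subsection{Big representations}

A representation $\sigma$ of $\pi_1(Y)$ is \emph{big} if it has infinite image on the normalization of every positive-dimensional subvariety through a very general point. This depends only on $\ker\sigma$, and it is preserved by generically finite pull-back. If $\sigma$ is not big, the general fibres of its $\Gamma$-reduction \cite{Ca94,K93} are smooth subvarieties of positive dimension on which $\sigma$ has finite image.

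\begin{thm}[{\cite[Th\'eor\`eme 1]{CCE15}}]\label{cce}
Let $X$ be compact K\"ahler, and let $\rho$ be a Zariski dense representation of $\pi_1(X)$ in a semisimple group, with torsion-free image. There is a fibration $sh_\rho:X\to Sh_\rho(X)$ onto a normal projective variety which contracts exactly the compact connected subspaces on which $\rho$ has finite image. It is a model of the $\Gamma$-reduction, and $\rho$ factors through a big representation of the fundamental group of a smooth model of $Sh_\rho(X)$.
\end{thm}

\begin{lem}\label{dense}
Let $\sigma:\pi_1(Y)\to G$ be big and Zariski dense in a simple group. Let $f:Z\to Y$ be a surjective morphism, with $Z$ smooth projective. If $V\subset Z$ is a connected smooth subvariety through a very general point and $f(V)$ is not a point, then $\sigma(\pi_1(V))$ is Zariski dense in $G$.
\end{lem}

\begin{proof}
The connected smooth subvarieties of $Z$ are the fibres of countably many smooth projective families $\mathcal V\to T$, with $T$ smooth, connected and quasi-projective. Since $V$ passes through a very general point, it belongs to a family which dominates $Z$. The image of $\pi_1(\mathcal V)$ has finite index in $\pi_1(Y)$, and the image of $\pi_1(V)$ is normal in $\pi_1(\mathcal V)$. So the Zariski closure of $\sigma(\pi_1(V))$ is normal in $G$. It is infinite, because $\sigma$ is big and $\pi_1(V)$ has finite index image in the fundamental group of the normalization of $f(V)$.
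\end{proof}

\subsection{Generic ampleness}

Let $\pi:P\to Y$ be the bundle of lines in $T_Y$ and $L=\mathcal O_P(1)$. Sections of $S^a\Omega^1_Y\otimes A^{-b}$ are sections of $aL-b\pi^*A$. By Kodaira's lemma one may replace $A$ by any big line bundle in the definition of generic ampleness. Since symmetric differentials pull back, and extend across subsets of codimension two, the notion is a birational invariant.

\begin{lem}\label{norm}
Let $p:Z\to Y$ be surjective and generically finite, with $Z$ smooth projective. Suppose that for every $z$ in a nonempty Zariski open set and every nonzero $v\in T_{p(z)}Y$, some section of $p^*(S^a\Omega^1_Y\otimes A^{-b})$, $a,b>0$, does not vanish at $(z,v)$. Then $\Omega^1_Y$ is generically ample. In particular generic ampleness descends along finite \'etale covers.
\end{lem}

\begin{proof}
Over the \'etale locus of $p$, take the elementary symmetric functions of the values of such a section on the fibres of $p$. They are locally bounded on $Y$, so they extend to sections of $S^{ja}\Omega^1_Y\otimes A^{-jb}$, $1\le j\le\deg p$. They all vanish at $v$ only if the given section vanishes at $(z,v)$ for every $z$ in the fibre.
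\end{proof}

\subsection{Harmonic bundles}

We use the following facts from \cite{Co88,S92}. A semisimple flat bundle $(E,D)$ on $Y$ has a harmonic metric, which is real-analytic in flat frames. One has $D=\nabla+\theta+\theta^*$, where $\nabla$ is the Chern connection of a holomorphic structure on $E$, $\theta$ is a Higgs field, $\nabla\theta=0$ and $\nabla^2=-[\theta,\theta^*]$. This construction is compatible with pull-backs and tensor operations. For $t\in\CC^*$, the Higgs bundle $(E,t\theta)$ corresponds to another semisimple flat bundle, whose monodromy has the same Zariski closure in the linear group of the fibre \cite[\S6]{S92}. Finally, the representations of given rank with nilpotent Higgs field have bounded traces at each element of $\pi_1(Y)$ \cite[Lemmas 2.7, 2.8]{S92}.

Let $s$ be a local holomorphic section of a harmonic bundle, with $\theta s=0$. The curvature formula gives
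\begin{equation}\label{levi}
\partial\bar\partial|s|^2(u,\bar u)=|\nabla_us|^2+|\theta_u^*s|^2,
\qquad D_{u+\bar u}\,s=\nabla_us+\theta_u^*s .
\end{equation}

\section{Compact leaves of equivariant maps}

\subsection{The tangent algebra}

Let $Z$ be a connected smooth projective variety of dimension $n$, with a K\"ahler form $\omega$. Let $U\subset Z$ be a nonempty Zariski open set. Its preimage $\widetilde U$ in the universal cover $\widetilde Z$ is connected. Let $H$ be a real algebraic group acting algebraically on a real algebraic manifold $M$. Let $\tau:\pi_1(Z)\to H$ be a homomorphism and $\Psi:\widetilde U\to M$ a $\tau$-equivariant real-analytic map.

\begin{defi}
The map $\Psi$ is \emph{admissible} if:
\begin{enumerate}[(i)]
\item there is a smooth closed semipositive $(1,1)$-form $\beta$ on $U$ whose kernel at each point is $\ker d\Psi$;
\item there is a continuous exhaustion function $F$ on $U$ whose lift is constant on the fibres of $\Psi$.
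\end{enumerate}
\end{defi}

Condition (ii) is automatic if $U=Z$. Let $2m$ be the maximal rank of $d\Psi$, and $U^\circ\subset U$ the dense open set where it is attained. On $U^\circ$, the kernel of $d\Psi$ is a foliation $\N$ with complex leaves. The \emph{tangent algebra} of $\Psi$ is
$$\ta(\Psi)=\{\xi\in\operatorname{Lie}H:\ \xi\cdot\Psi(z)\in\operatorname{Im}d\Psi_z\ \text{for all } z\in\widetilde{U}^\circ\}.$$
It is a real subspace, invariant under $\Ad\tau(\pi_1(Z))$. The condition on $\xi$ is the analytic identity $(\xi\cdot\Psi)\wedge\Lambda^{2m}d\Psi=0$. So it holds everywhere as soon as it holds on a nonempty open set.

\subsection{The compactness criterion}

\begin{thm}\label{leaves}
If $\Psi$ is admissible and $\ta(\Psi)=0$, then the union of the compact leaves of $\N$ contains a set of positive measure.
\end{thm}

\begin{proof}
If $m=0$, then $F$ is constant and $Z$ is a leaf. Assume $m>0$. Choose a small connected real-analytic transversal $S$ through a point $s_0\in U^\circ$, and lift it to $\widetilde U$. Then $\Psi$ identifies $S$ with a submanifold $\Sigma\subset M$, and no nonzero $\xi\in\operatorname{Lie}H$ is everywhere tangent to $\Sigma$.

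\emph{Step 1: there is a closed ball $S'\subset S$ around $s_0$ which meets every leaf in a finite set.}
For $s\in S$, let $K_r(s)$ be the space of those $\xi$ whose normal component along $\Sigma$ has zero $r$-jet at $\Psi(s)$. By analyticity $\bigcap_rK_r(s_0)=0$. So $K_r(s_0)=0$ for some $r\geq1$, and then $K_r(s)=0$ on a closed ball $S'$. Let $j(s)$ be the $r$-jet of $\Sigma$ at $\Psi(s)$. The map $j$ is analytic, with values in the real algebraic manifold of $r$-jets of submanifolds of $M$, on which $H$ acts algebraically.

The germ at $\Psi(z)$ of the image under $\Psi$ of a small neighbourhood of $z$ is constant as $z$ moves in a lifted leaf. Hence, if $s$ and $s'$ lie on the same leaf in $Z$, some $\tau(\gamma)$ sends $j(s)$ to $j(s')$. It therefore suffices to show that $S'\cap j^{-1}(O)$ is finite for each $H$-orbit $O$.

The orbit $O$ is a semialgebraic submanifold, so this set is semianalytic and relatively compact in $S$. If it is infinite, it contains a smooth arc $s(t)$ with $s'(0)\ne0$. Write $j(s(t))=g(t)j(s(0))$, with $g(t)\in H$ smooth and $g(0)=1$. The $r$-jet of $g(t)^{-1}\Sigma$ at $\Psi(s(0))$ is independent of $t$. Differentiating gives $g'(0)\in K_r(s(0))=0$. But $g'(0)\cdot\Psi(s(0))=d\Psi(s'(0))\neq0$, a contradiction.

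\emph{Step 2: for almost every $s\in S'$, the lifted leaf $\widetilde V_s$ through $s$ is closed in $\widetilde Z$.}
Shrinking $S$ and $S'$, choose a smooth map $\lambda:M\to\RR^{2m}$ such that $\lambda\circ\Psi$ maps $S$ diffeomorphically onto an open set. By Sard's theorem, $\lambda\Psi(s)$ is a regular value of $\lambda\circ\Psi$ for almost every $s$. The corresponding fibre lies in $\widetilde U^\circ$, is closed in $\widetilde U$, and has $\widetilde V_s$ as a connected component. The exhaustion $F$ is constant on $\widetilde V_s$, so $\widetilde V_s$ is closed in $\widetilde Z$.

\emph{Step 3: a set of leaves of positive measure has finite volume.}
Since $\beta$ is closed with kernel $\N$, the form $\beta^m$ is a holonomy invariant transverse volume form. By Step 1, selecting the lexicographically smallest point in each leaf defines a Borel set $S''\subset S'$ which meets exactly once each leaf meeting $S'$. It has positive measure, since $S'$ is covered by countably many holonomy images of subsets of $S''$. The leaves $V_s$, $s\in S''$, lie in a compact set $\{F\le c\}$. Fubini's theorem in foliated charts gives
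$$\int_{s\in S''}\Big(\int_{V_s}\omega^{n-m}\Big)\beta^m\le\int_{\{F\le c\}}\beta^m\wedge\omega^{n-m}<\infty .$$
So $V_s$ has finite volume for almost every $s\in S''$.

\emph{Step 4.} Let $s\in S''$ satisfy the conclusions of Steps 2 and 3. Then $V_s$ is a closed complex submanifold of finite volume in the covering $\widetilde Z/\operatorname{Stab}(\widetilde V_s)$ of $Z$. By Lelong's inequality, the balls of a fixed small radius centred on $V_s$ each contain a definite amount of its volume. So $V_s$ is bounded in this complete manifold, hence compact.
\end{proof}

\begin{cor}\label{crit}
Let $f:Z\to Y$ and $\sigma$ be as in Lemma \ref{dense}. Suppose that $\Psi$ is admissible, that $\ta(\Psi)=0$, and that $\N\not\subset\ker df$ at generic points. Then for all $z$ in a subset of $\widetilde U$ of positive measure, $\Psi(z)$ is fixed by a subgroup of $\pi_1(Z)$ whose image under $\sigma$ is Zariski dense.
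\end{cor}

\begin{proof}
Discarding a set of measure zero, the compact leaves given by Theorem \ref{leaves} pass through very general points and are not contracted by $f$. The stabilizer of a lifted leaf fixes the value of $\Psi$ on it. Apply Lemma \ref{dense}.
\end{proof}

\section{The case of a non-nilpotent Higgs field}

\begin{thm}\label{nonnil}
Let $\sigma:\pi_1(Y)\to G$ be big and Zariski dense in a simple group. If the Higgs field of $\Ad\sigma$ is not nilpotent, then $\Omega^1_Y$ is generically ample.
\end{thm}

The proof has three steps.
\begin{enumerate}[1.]
\item The polar divisors of the spectral projectors are big.
\item The spectral forms generate the cotangent space at a general point.
\item Their resultants give the required symmetric differentials.
\end{enumerate}

\subsection{Spectral projectors}

Let $(E,\theta)$ be the Higgs bundle of $\Ad\sigma$. Choose a generically finite surjection $p:Z\to Y$, with $Z$ connected, smooth and projective, over which the characteristic polynomial splits:
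$$\det(t-\theta)=\prod_{j=1}^{\ell}(t-\alpha_j)^{m_j},\qquad \alpha_j\in H^0(Z,p^*\Omega^1_Y)\ \text{distinct}.$$
We have $\sum m_j\alpha_j=0$, and $\ell\ge2$ because $\theta$ is not nilpotent.

For a nonempty proper subset $I\subset\{1,\dots,\ell\}$, let $\Pi_I$ be the projector onto the sum of the generalized eigenspaces of the $\alpha_i$, $i\in I$, along the others. It is a meromorphic endomorphism of $p^*E$. It commutes with $\theta$ and is not scalar. After blowing up $Z$, we can write $\Pi_I=S_I/s_I$ for all $I$. Here $s_I$ is the canonical section of an effective divisor $D_I$, and $S_I$ is a nowhere vanishing section of $\End(p^*E)\otimes\mathcal O(D_I)$. Put
$$r_I=\prod_{i\in I,\ j\notin I}(\alpha_i-\alpha_j)^{m_im_j},$$
a section of a symmetric power of $p^*\Omega^1_Y$.

\begin{lem}\label{res}
The section $r_I$ is divisible by $s_I$. In particular, along each component of $D_I$ some $\alpha_i-\alpha_j$, $i\neq j$, vanishes.
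\end{lem}

\begin{proof}
Let $v$ be a local section of $p^*T_Y$. Write $\det(t-\theta_v)=Q_1Q_2$, where $Q_1$ collects the factors indexed by $I$. There is a B\'ezout identity $R_1Q_1+R_2Q_2=r_I(v)$, with coefficients polynomial in the $\alpha_j(v)$. Hence $r_I(v)\Pi_I=(R_2Q_2)(\theta_v)$ is holomorphic, and $S_I$ vanishes nowhere.
\end{proof}

\subsection{Bigness of the polar divisors}

Fix $I$, and write $\Pi=\Pi_I$ and $U=Z\setminus D_I$. For $a=1,2$, let $h_a$ be the harmonic metric of $(E,a\theta)$ and $\Ad\sigma_a$ its monodromy. Thus $\sigma_1=\sigma$, and $\sigma_2$ is also Zariski dense in $G$. Let $\Pi^{*_a}$ be the adjoint of $\Pi$ for $h_a$. Reading $(\Pi,\Pi^{*_a})$ in a flat frame for $\sigma_a$ gives a $\sigma_a$-equivariant real-analytic map
$$\Psi_a:\widetilde U\to\End(\g)^2,\qquad \g=\operatorname{Lie}G.$$
Put $F_a=\tr(\Pi\,\Pi^{*_a})$ and $\beta_a=i\partial\bar\partial F_a$. The function $F_a$ is an exhaustion of $U$ and factors through $\Psi_a$.

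For either metric, with its own Chern connection and Higgs field, we have
$$D_{u+\bar u}\Pi=\nabla_u\Pi+[\theta_u^*,\Pi],\qquad
D_{u+\bar u}\Pi^*=\big(\nabla_u\Pi-[\theta_u^*,\Pi]\big)^*.$$
By \eqref{levi}, $\beta_a$ is semipositive and $\ker\beta_a=\ker d\Psi_a$ at each point. So $\Psi_a$ is admissible. Let $\N_a$ be its foliation.

\begin{lem}\label{same}
At generic points, $\N_1=\N_2$.
\end{lem}

\begin{proof}
By symmetry it suffices to prove $\N_1\subset\N_2$. Let $m$ be the generic rank of $\beta_1$. We may assume $m<d$. Since $dF_1$ vanishes on $\N_1$, we have $dF_1\wedge\beta_1^m=0$. So for any smooth compactly supported $\chi\ge0$ on $\RR$, the form $T=\chi(F_1)\beta_1^m\wedge\omega^{d-m-1}$ is closed and has compact support in $U$. Stokes' formula gives $\int\beta_2\wedge T=0$. The integrand is nonnegative, so $\beta_2\wedge\beta_1^m\wedge\omega^{d-m-1}=0$. This says that $\beta_2$ vanishes on $\N_1$.
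\end{proof}

\begin{prop}\label{big}
The form $\beta_1$ is positive definite at generic points, and $D_I$ is big.
\end{prop}

\begin{proof}
Consider $\Psi=(\Psi_1,\Psi_2)$, which is equivariant for $(\sigma_1,\sigma_2)$. We regard $H=G\times G$ as a real algebraic group. The map $\Psi$ is admissible, with form $\beta_1+\beta_2$, and its foliation is generically $\N_1$. We claim that $\ta(\Psi)=0$.

For a semisimple local system on $Z$, consider the maximum of the spectral radius of its Higgs field over unit tangent vectors. It is unchanged by complex conjugation, which transposes the Higgs field. It is nonzero for $\Ad\sigma_1$ and twice as large for $\Ad\sigma_2$. Both representations are irreducible on $\pi_1(Z)$. Hence the underlying real representations have no common constituent, and the invariant subspace $\ta(\Psi)\subset\g\oplus\g$ is the sum of its intersections with the two factors.

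Let $(\xi,0)\in\ta(\Psi)$. At a generic point $z$ there is a vector $u$ with $d\Psi_1(u)=\xi\cdot\Psi_1(z)$ and $d\Psi_2(u)=0$. Lemma \ref{same} gives $d\Psi_1(u)=0$. So $\ad\xi$ commutes with $\Pi(z)$, read in the flat frame, for all $z$. The elements $\xi\in\g$ with this last property form an invariant complex subspace. It is not $\g$, by Schur's lemma, so it is zero. The second factor is treated in the same way, and the claim follows.

If $\N_1\neq0$, Corollary \ref{crit} gives a Zariski dense subgroup of $G$ commuting with a non-scalar $\Pi(z)$. This is impossible, so $\beta_1$ is generically positive definite.

The form $\eta=i\partial\bar\partial\log(1+F_1)$ is locally $i\partial\bar\partial\log(|s_I|^2+|S_I|^2)$. It therefore extends smoothly to $Z$, and represents $2\pi c_1(D_I)$. By \eqref{levi} and the Cauchy--Schwarz inequality, $i\partial F_1\wedge\bar\partial F_1\le F_1\beta_1$. Thus $\eta\ge(1+F_1)^{-2}\beta_1$ on $U$. So $D_I$ is nef and $D_I^d>0$.
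\end{proof}

\subsection{Construction of symmetric differentials}

\begin{lem}\label{span}
The $\alpha_j$ generate $p^*\Omega^1_Y$ at a general point of $Z$.
\end{lem}

\begin{proof}
Let $a_j$ be the image of $\alpha_j$ in $H^0(Z,\Omega^1_Z)$. These forms are closed and distinct. Let $r$ be the generic rank of their span, and $\gamma=i\sum a_j\wedge\bar a_j$. Suppose that $r<d$. With $\eta$ as above,
$$2\pi\int_{D_I}\gamma^r\wedge\omega^{d-r-1}=\int_Z\eta\wedge\gamma^r\wedge\omega^{d-r-1}>0 .$$
So near a general point of some component $D$ of $D_I$, there are $r$ of the $a_j$ which are independent on $D$. Write them as $dz_1,\dots,dz_r$. Every $a_j$ is closed and lies in their span, so it is locally a pull-back by $(z_1,\dots,z_r)$. This map sends $D$ onto an open subset of $\CC^r$. By Lemma \ref{res}, some $a_i-a_j$ with $i\ne j$ vanishes at the points of $D$. It then vanishes identically, a contradiction.
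\end{proof}

\begin{proof}[Proof of Theorem \ref{nonnil}]
By Proposition \ref{big} there are $c>0$ and, for each $I$, a nonzero section $t_I$ of $\mathcal O(cD_I)\otimes p^*A^{-1}$. By Lemma \ref{res}, $(r_I/s_I)^c\,t_I$ is a holomorphic section of $p^*(S^a\Omega^1_Y\otimes A^{-1})$ for some $a>0$.

Let $z$ be a point where the $\alpha_j$ generate $p^*\Omega^1_Y$ and no $t_I$ vanishes. Let $v\in T_{p(z)}Y$ be nonzero. The numbers $\alpha_j(v)$ are not all zero and $\sum m_j\alpha_j(v)=0$, so they are not all equal. For $I=\{j:\alpha_j(v)=\alpha_1(v)\}$ we get $r_I(v)\ne0$. Lemma \ref{norm} concludes.
\end{proof}

\begin{rem}
Lemma \ref{span} implies that $d$ is at most the rank of $G$. This bound for non-rigid representations is due to Zuo \cite{Z94}.
\end{rem}

\section{Rigidity and integrality}

A representation is \emph{strongly irreducible} if it is irreducible on every subgroup of finite index. Equivalently, the identity component of its Zariski closure acts irreducibly.

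Let $\mathcal F$ be a finite family of morphisms $F\to Y$ from connected smooth projective varieties, containing the identity of $Y$. For $N\geq2$, let $\R(\mathcal F,N)$ be the set of isomorphism classes of rank $N$ complex representations of $\pi_1(Y)$ which have trivial determinant and are strongly irreducible on every member of $\mathcal F$. This set is stable under $\operatorname{Aut}(\CC)$.

\subsection{Finiteness}

\begin{prop}\label{finite}
Suppose that $\Omega^1_Y$ is not generically ample. Let $\sigma:\pi_1(Y)\to G$ be big and Zariski dense in a simple group of dimension $N$. There is a family $\mathcal F$ such that $\R(\mathcal F,N)$ contains $\Ad\sigma$, is finite, and consists of isolated points of the character variety of $SL_N$.
\end{prop}

\begin{proof}
Let $R$ be one of the finitely many irreducible components of $\operatorname{Hom}(\pi_1(Y),SL_N(\CC))$. Choose $\tau\in R$ lying in no proper closed subset defined over $\bar\QQ$. Reducibility on a given subgroup is a closed condition defined over $\QQ$. So if $\tau$ is not strongly irreducible on some $F\to Y$, no point of $R$ is.

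We may therefore discard $R$ unless $\tau$ is strongly irreducible. In that case, on a finite \'etale cover $Y'$, the Zariski closure of $\tau$ is connected, and it is semisimple because $\det\tau=1$. Let $\tau_j$ be the projections of $\tau|_{\pi_1(Y')}$ to its adjoint simple factors.

Suppose that some $\tau_j$ is not big. Let $F\subset Y'$ be a very general fibre of its $\Gamma$-reduction, and add $F\to Y$ to $\mathcal F$. The connected monodromy group of $\tau$ on $F$ lies in the product of the other simple factors, so it commutes with non-scalar matrices. Hence $R$ contains no member of $\R(\mathcal F,N)$. On the other hand $\Ad\sigma$ is strongly irreducible on $F$, by Lemma \ref{dense}.

Suppose now that all $\tau_j$ are big. By Lemma \ref{norm}, $\Omega^1_{Y'}$ is not generically ample. By Theorem \ref{nonnil}, all $\tau_j$ have nilpotent Higgs field, and hence so does $\tau$. The same argument applies to every conjugate of $\tau$ under $\operatorname{Aut}(\CC)$. For each $\gamma\in\pi_1(Y)$, the conjugates of $\tr\tau(\gamma)$ are therefore bounded, so this number is algebraic. By the choice of $\tau$, all trace functions are constant on $R$. Thus $R$ has a single point as its image in the character variety.

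Only components of this last kind meet $\R(\mathcal F,N)$, and the proposition follows.
\end{proof}

\subsection{Integrality}

We use the following results on lisse sheaves over a finite field of characteristic $p$. Let $\ell,\ell'\neq p$ be primes, and fix an isomorphism $\bar\QQ_\ell\simeq\bar\QQ_{\ell'}$. An irreducible lisse $\bar\QQ_\ell$-sheaf with determinant of finite order on a smooth variety is pure of weight zero. It has a \emph{companion}: a lisse $\bar\QQ_{\ell'}$-sheaf with the same characteristic polynomials of Frobenius \cite{Laf02,De12,Dr12}.

Pure lisse sheaves are geometrically semisimple \cite{De80}. Let $V,V'$ be pure of weight zero on a smooth projective geometrically connected variety. Then $H^i(V^\vee\otimes V')$ is pure of weight $i$ \cite{De80}, so the dimension of the space of geometric homomorphisms $V\to V'$ can be read from the $L$-function of $V^\vee\otimes V'$. This dimension is therefore preserved by passing to companions.

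The next proof is that of \cite{EG18}, with $\R(\mathcal F,N)$ in place of the set of cohomologically rigid local systems.

\begin{prop}\label{integral}
If $\R=\R(\mathcal F,N)$ is finite, the traces of its members are algebraic integers.
\end{prop}

\begin{proof}
Since $\R$ is finite and stable under $\operatorname{Aut}(\CC)$, its members are defined over a ring $\mathcal O_K[1/M]$, with $K$ a number field. Fix a prime $\ell\nmid M$, an isomorphism $\CC\simeq\bar\QQ_\ell$, and the residue field $\kappa$ of $K$ at the corresponding place. Let $\ell'$ be any prime and $\CC\simeq\bar\QQ_{\ell'}$ any isomorphism. It suffices to prove that the traces are integral in $\bar\QQ_{\ell'}$.

Spread out $Y$ and $\mathcal F$ to smooth projective schemes with geometrically connected fibres over a finitely generated ring. Choose a closed point $s$ whose characteristic $p$ does not divide $\ell\ell'\,|GL_N(\kappa)|$. The specialization maps of \'etale fundamental groups are surjective, compatible with the morphisms in $\mathcal F$, and bijective on prime-to-$p$ quotients \cite[Exp.~X]{SGA1}.

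For $\lambda\in\{\ell,\ell'\}$, let $\R_\lambda$ be the set of isomorphism classes of lisse $\bar\QQ_\lambda$-sheaves on $Y_{\bar s}$ which have rank $N$ and trivial determinant, and are strongly irreducible on each $F_{\bar s}$. Specialization gives an injection $\R_\lambda\to\R$, whose image consists of representations with $\lambda$-integral traces. For $\lambda=\ell$ it is bijective, since the $\ell$-adic monodromy group of each member of $\R$ is profinite of order prime to $p$.

Frobenius permutes the finite set $\R_\ell$. After a finite extension of the residue field it fixes each member. Each member then descends to a Weil sheaf on $Y_s$. After a constant twist, this is a lisse sheaf with trivial determinant \cite[1.3.14]{De80}. Its companion has rank $N$ and trivial determinant.

Apply the invariance of geometric homomorphisms on each connected finite \'etale cover of each $F_{\bar s}$, which is defined over some finite field. It shows that the companions belong to $\R_{\ell'}$. Applied on $Y_{\bar s}$, it shows that they are pairwise non-isomorphic. Hence $|\R_{\ell'}|\ge|\R_\ell|=|\R|$, and $\R_{\ell'}\to\R$ is surjective.
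\end{proof}

\subsection{The associated variation of Hodge structure}\label{vhs}

Suppose that $\Omega^1_Y$ is not generically ample, and let $\sigma$ be big and Zariski dense in a simple group $G$. By the two propositions, the field $k$ generated by the traces of $\Ad\sigma$ is a number field, and these traces are integral.

By Vinberg's theorem \cite{Vi71}, $G$ has a $k$-form $\mathbf G$ with $\sigma(\pi_1(Y))\subset\mathbf G(k)$, and $k$ does not change when $\pi_1(Y)$ is replaced by a subgroup of finite index. As $\Ad\sigma$ is absolutely irreducible with integral traces, its image spans an $\mathcal O_k$-order. So it preserves a lattice, and $\sigma(\pi_1(Y))$ lies in an arithmetic group $\Lambda$.

For each embedding $\iota:k\to\CC$, the conjugate $\Ad\sigma^\iota$ is isolated in the character variety, hence fixed by the action of $\CC^*$. By \cite[\S4]{S92} it underlies a polarized real variation of Hodge structure of weight zero, compatible with the Lie bracket. In particular $k$ is totally real. Let $H_\iota$ be the real group $\mathbf G\otimes_\iota\RR$, with Lie algebra $\h_\iota$ and complexified Lie algebra $\g_\iota$. At each point of $\widetilde Y$ we have a grading of Lie algebras
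$$\g_\iota=\bigoplus_j\g_\iota^j,\qquad \overline{\g_\iota^j}=\g_\iota^{-j},\qquad \theta_\iota:T_Y\to\g_\iota^{-1}.$$
The grading is preserved by $\nabla$, and $\theta_\iota$ acts by the bracket. Let $e_\iota\in i\h_\iota$ be the element acting by $j$ on $\g_\iota^j$. It is nonzero exactly when $H_\iota$ is not compact.

Let $\mathcal P$ be the set of places $\iota$ with $H_\iota$ not compact. For $J\subset\mathcal P$, write $\h_J$, $\g_J$, $\theta_J$ for the direct sums over $J$. We record two facts.

\begin{enumerate}[(1)]
\item \emph{$\theta_{\mathcal P}$ is injective at a general point.} Indeed, $\Lambda$ acts properly discontinuously on the product of the period domains. So $\sigma$ has finite image on the fibres of the period map of $Y$, which is therefore generically finite.
\item \emph{A subspace of $\h_J$ invariant under a finite index subgroup of $\pi_1(Y)$ is a sum of factors $\h_\iota$.} Indeed, the $\h_\iota$ are irreducible under this subgroup and have distinct characters.
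\end{enumerate}

\section{The case of a discrete variation of Hodge structure}

We keep the notation of \S\ref{vhs}. A place $\iota\in\mathcal P$ is \emph{of Shimura type} if $\g^j_\iota=0$ for $|j|\ge2$. The period domain is then the irreducible bounded symmetric domain $B_\iota$ of $H_\iota$, and $\dim B_\iota=\dim\g_\iota^{-1}$. Put
$$\nu(B_\iota)=\min\{\dim[\g_\iota^1,s]:\ 0\ne s\in\g_\iota^{-1}\}.$$
This is the codimension of the largest null space of the bisectional curvature. Its values are classical \cite{Mok89}:
$$\begin{array}{c|cccccc}
B& \mathrm I_{a,b}&\mathrm{II}_n&\mathrm{III}_n&\mathrm{IV}_n\ (n\geq3)&\mathrm V&\mathrm{VI}\\ \hline
\nu(B)&a+b-1&2n-3&n&n-1&11&17\\
\rk B&\min(a,b)&\lfloor n/2\rfloor&n&2&2&3
\end{array}$$
In particular $\rk B\le\nu(B)\le\dim B$, and $\nu(B)=\dim B$ for a ball.

\begin{thm}\label{main}
Let $\sigma:\pi_1(Y)\to G$ be big and Zariski dense in a simple group, and suppose that $\Omega^1_Y$ is not generically ample. Then every $\iota\in\mathcal P$ is of Shimura type, and the period map $\widetilde Y\to B=\prod_{\mathcal P}B_\iota$ is generically immersive. Moreover there is a partition $\mathcal P=I\sqcup I'$, with $I\neq\emptyset$, such that
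\begin{equation}\label{ineq}
2\sum_{\iota\in I}\nu(B_\iota)+\sum_{\iota\in I'}\dim B_\iota\le 2d-1,
\qquad \sum_{\iota\in I'}\dim B_\iota\le d-1 .
\end{equation}
\end{thm}

\subsection{The kernel of the Higgs field}

\begin{lem}\label{kernel}
Let $J\subset\mathcal P$, and suppose that $\theta_J$ is nowhere injective. Then every $\iota\in J$ is of Shimura type, and $\theta_J:T_Y\to\g_J^{-1}$ is surjective at a general point.
\end{lem}

\begin{proof}
We use induction on $J$, the empty case being trivial. Let $\Psi=(e_\iota)_{\iota\in J}:\widetilde Y\to i\h_J$, read in flat frames. Since $\nabla e_\iota=0$, we have
$$d\Psi(u)=\theta_{J,u}-\theta^*_{J,u}.$$
So $\Psi$ is admissible, with the closed form $\beta(u,\bar u)=|\theta_{J,u}|^2$, and its foliation is not zero.

A Zariski dense subgroup cannot fix $e_\iota\ne0$. By Corollary \ref{crit}, $\ta(\Psi)\ne0$, and by (2) it contains a factor $\h_\iota$. At a generic point, for every $\xi=\sum\xi_j\in\h_\iota$, there is then a vector $u\in\ker\theta_{J\setminus\iota}$ with
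$$\theta_{\iota,u}-\theta_{\iota,u}^*=[\xi,e_\iota]=-\sum_j j\,\xi_j .$$
Hence $\iota$ is of Shimura type, and $\theta_\iota$ maps $\ker\theta_{J\setminus\iota}$ onto $\g_\iota^{-1}$. The induction hypothesis for $J\setminus\iota$ finishes the proof.
\end{proof}

\subsection{A null subvariety}

By (1), $v\mapsto\CC\,\theta_{\mathcal P}(v)$ is a rational map from $P$ to the bundle of lines in $\g_{\mathcal P}^{-1}$. Resolve it by a modification $\mu:P'\to P$ which is an isomorphism over a Zariski open subset of $Y$. We obtain a line subbundle $\mathcal L$ of the pull-back of $\g_{\mathcal P}^{-1}$. Put $L_0=\mathcal L^{-1}$. Then $\mu^*L-L_0$ is an effective divisor which does not dominate $Y$.

A local generator $s$ of $\mathcal L$ commutes with $\theta$. For a tangent vector $w$ to $P'$, with image $u$ in $T_Y$, formula \eqref{levi} gives
\begin{equation}\label{curv}
\partial\bar\partial\log|s|^2(w,\bar w)=\frac{|(\nabla_ws)^\perp|^2+|[\theta_u^*,s]|^2}{|s|^2},
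\end{equation}
where $\perp$ denotes the component orthogonal to $s$. So $L_0$ is nef.

\begin{lem}\label{null}
There is a subvariety $W_0\subset P'$ dominating $Y$ with $L_0^{\dim W_0}\cdot W_0=0$.
\end{lem}

\begin{proof}
If $L_0$ is not big, take $W_0=P'$. Otherwise we use Nakamaye's theorem: the augmented base locus of the nef and big bundle $L_0$ is the union of finitely many subvarieties on which $L_0$ has zero top self-intersection \cite{Nak00}, \cite[\S10.3]{Laz04}. Suppose that none of them dominates $Y$. Then, for suitable $a,b>0$, the bundle $aL_0-b\mu^*\pi^*A$ has no base point over a nonempty Zariski open subset of $Y$. The same holds for $aL-b\pi^*A$, so $\Omega^1_Y$ is generically ample, contrary to our assumption.
\end{proof}

Let $W\to W_0$ be a resolution and $f:W\to Y$ the projection. Write $s=(s_\iota)_{\iota\in\mathcal P}$, and let $I$ be the set of $\iota$ for which $s_\iota$ is not identically zero on $W$. Blowing up $W$, we may assume that for every nonempty $J\subset I$ the projection $s_J$ spans, at general points, a line subbundle $\mathcal L_J\subset f^*\g_J^{-1}$.

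Reading $\mathcal L_J$ in flat frames gives an equivariant real-analytic map $\Psi_J:\widetilde W\to\PP(\g_J)$. Its differential is
\begin{equation}\label{dpsi}
d\Psi_J(w)=\nabla_ws_J+[\theta_u^*,s_J]\pmod{\CC s_J},\qquad u=df(w),
\end{equation}
where $s_J$ stands for a local generator of $\mathcal L_J$. The two terms have degrees $-1$ and $0$. Formula \eqref{curv} applies to $\mathcal L_J$ and shows that $\Psi_J$ is admissible, $\beta$ being the curvature form of $\mathcal L_J^{-1}$. The kernel of $d\Psi_J$ is that of the complex linear map
$$\delta_J:T_W\to(\g_J^{-1}/\CC s_J)\oplus\overline{\g_J^0},\qquad
w\mapsto\big(\nabla_ws_J,\ [\theta_u^*,s_J]\big).$$
Here the bar means that $\g_J^0$ is given the conjugate complex structure. At generic points $\ker\delta_J\subset\ker\delta_{J'}$ for $J'\subset J$, with the convention $\delta_\emptyset=0$.

By Lemma \ref{null}, the semipositive form \eqref{curv} is degenerate at every point of $W$. So $\ker\delta_I\ne0$. At a general point, $W\to P$ is an immersion and $\theta_{\mathcal P}$ is injective, so $\delta_I$ is injective on $\ker df$. Consequently $\ker\delta_J\not\subset\ker df$ at generic points, for every $J\subset I$.

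\begin{lem}\label{lines}
Let $J\subset I$ be nonempty. Every $\iota\in J$ is of Shimura type, and at generic points
$$\rk\delta_J\ge2\sum_{\iota\in J}\nu(B_\iota)-1 .$$
\end{lem}

\begin{proof}
We use induction on $J$. A Zariski dense subgroup preserves no line in $\g_\iota$. So $\ta(\Psi_J)\ne0$ by Corollary \ref{crit}, and $\ta(\Psi_J)$ contains a factor $\h_\iota$ by (2). Put $J'=J\setminus\iota$, and work at a generic point. For each $\xi=\sum\xi_j\in\h_\iota$ there is a vector $w$ with
$$d\Psi_J(w)=[\xi,s_\iota]\pmod{\CC s_J}.$$

Compare degrees with \eqref{dpsi}. We find $[\xi_j,s_\iota]=0$ for $j<0$. So the centralizer $\mathfrak c$ of $\g_\iota^{<0}$ in $\g_\iota^{-1}$ is not zero. Choose a Cartan subalgebra containing $e_\iota$, and a system of positive roots for which $e_\iota$ is dominant. The $\g^0_\iota$-module $\mathfrak c$ contains a lowest weight vector. This vector is killed by all negative root vectors of $\g_\iota$, so it belongs to the lowest root. The lowest root has minimal degree, and this degree is thus $-1$. Hence $\iota$ is of Shimura type.

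The same comparison gives
$$\delta_{J'}(w)=0,\qquad \delta_J(w)=\big([\xi_0,s_\iota],[\xi_1,s_\iota]\big).$$
Here $\xi_1\in\g_\iota^1$ is arbitrary, and $\xi_0$ ranges independently over a real form of $\g^0_\iota$. So the complex subspace $\delta_J(\ker\delta_{J'})$ contains the direct sum of $[\g^1_\iota,s_\iota]$ and of the image of $[\g^0_\iota,s_\iota]$ modulo $\CC s_J$.

The maps $\ad s_\iota:\g_\iota^1\to\g_\iota^0$ and $\ad s_\iota:\g_\iota^0\to\g_\iota^{-1}$ are transposed to each other, up to sign, under the Killing form. They have the same rank, which is at least $\nu(B_\iota)$. If $J'=\emptyset$, we get $\rk\delta_J\ge2\nu(B_\iota)-1$. If $J'\neq\emptyset$, then $s_J\notin\g_\iota$ and nothing is lost modulo $\CC s_J$. In that case $\rk\delta_J\ge\rk\delta_{J'}+2\nu(B_\iota)$, and the induction hypothesis concludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $I'=\mathcal P\setminus I$. The general fibre of $W_0\to Y$ lies in $\PP(\ker\theta_{I'})$. So $\theta_{I'}$ is nowhere injective, and Lemma \ref{kernel} applies to $I'$. Together with Lemma \ref{lines}, it shows that every place in $\mathcal P$ is of Shimura type. The period map is generically immersive by (1).

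Let $b=\sum_{I'}\dim B_\iota$. By Lemma \ref{kernel}, $\ker\theta_{I'}$ has dimension $d-b$ at a general point. Hence $b\le d-1$ and $\dim W\le 2d-b-1$. Finally
$$2\sum_{\iota\in I}\nu(B_\iota)-1\le\rk\delta_I\le\dim W-1\le2d-b-2 .\qedhere$$
\end{proof}

\section{Structure of Shafarevich varieties}

\subsection{Simple groups}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $Y$ be a smooth projective model of $Sh_\rho(X)$, and $\sigma$ the big representation given by Theorem \ref{cce}. Suppose that (a) fails. Then \S\ref{vhs} and Theorem \ref{main} provide $k$, $\mathbf G$, $\Lambda$ and $B$. We replace $\Lambda$ by its finite index subgroup acting holomorphically on $B$, which still contains the monodromy.

Adding the inequalities \eqref{ineq} gives
$$2\rk B\le2\sum_{I}\nu(B_\iota)+2\sum_{I'}\dim B_\iota\le3d-2 .$$
If $B$ had rank one, it would be a ball, and \eqref{ineq} would give $2\dim B\le2d-1$. This contradicts $d\le\dim B$. So $\rk B\ge2$.

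Pull the period map back to a modification of $X$ which maps to $Y$. Since $B$ is a bounded domain, the resulting map descends to a $\rho$-equivariant holomorphic map $\widetilde X\to B$. A compact connected subspace of $X$ with finite monodromy has a finite cover mapping to $B$, so it is contracted in $\Lambda\backslash B$. Conversely, the monodromy of a contracted connected subspace lies in the stabilizer in $\Lambda$ of a point of $B$, which is finite. So $sh_\rho$ is the Stein factorization of $X\to\Lambda\backslash B$.

The last assertion of the theorem is Example \ref{sharp} below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
The case $d=1$ is excluded by the rank bounds. For $d=2$, \eqref{ineq} allows only one disc in $I$ and at most one disc in $I'$. So $B$ is the bidisc.

Let $d=3$. A factor indexed by $I$ has $\nu\le2$, so it is the disc, the two-dimensional ball or the Siegel space of genus two. The group $G$ is accordingly of type $A_1$, $A_2$ or $C_2$, and all factors of $B$ are isomorphic. In type $A_1$, \eqref{ineq} allows at most three factors. In the other two types it allows only one. Since $\dim B\ge3$, the domain $B$ is the tridisc or the Siegel space.

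In all cases $\dim B=d$. The finite map from the compact variety $Sh_\rho(X)$ to $\Lambda\backslash B$ is therefore surjective.
\end{proof}

\subsection{Semisimple groups}

\begin{proof}[Proof of Theorem \ref{t2}]
After a finite \'etale cover, the Zariski closure of $\rho$ is connected. Let $\rho_j$ be the projections of $\rho$ to its adjoint simple factors. By Selberg's lemma we may also assume that $\rho$ and all $\rho_j$ have torsion-free image. A subgroup has finite image under $\rho$ if and only if it has finite image under every $\rho_j$. So $sh_\rho$ is the Stein factorization of $X\to\prod_jSh_{\rho_j}(X)$. Apply Theorem \ref{t1} to each $\rho_j$. When (a) fails, compose with the finite map $Sh_{\rho_j}(X)\to\Lambda_j\backslash B_j$.
\end{proof}

\subsection{Optimality}

\begin{ex}\label{sharp}
Let $2\le d\le r\le\frac32d-1$. Take a quaternion algebra over a totally real field of degree $r+1$ which is split at exactly $r$ real places. It gives a torsion-free irreducible cocompact arithmetic lattice $\Lambda\subset PSL_2(\RR)^r$. Let $Y$ be a smooth complete intersection of dimension $d$ of very ample divisors in $\Lambda\backslash\Delta^r$, where $\Delta$ is the disc.

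By the Lefschetz theorem $\pi_1(Y)=\Lambda$. The first projection $\rho:\Lambda\to PGL_2(\CC)$ is faithful and Zariski dense. The universal cover of $Y$ is Stein, so $Sh_\rho(Y)=Y$. The domain attached to $\rho$ is $B=\Delta^r$. We show that $\Omega^1_Y$ is not generically ample.

The cotangent bundle of $\Lambda\backslash\Delta^r$ is a direct sum of nef line bundles $K_1,\dots,K_r$, with $K_i^2=0$ in real cohomology. So $L$ is nef on $P$. The coordinates $v_i$ of a tangent vector are sections of $L-K_i$. The locus $v_1=\dots=v_{d-1}=0$ meets every fibre of $P\to Y$, so it has a component $W$ dominating $Y$.

On $W$ the sections $v_d,\dots,v_r$ have no common zero. Hence $\prod_{i=d}^r(L-K_i)=0$ on $W$. Multiplying by $\prod_{i=d}^r(L+K_i)$ gives $L^{2(r-d+1)}=0$ on $W$. Since $2(r-d+1)\le d\le\dim W$, the nef bundle $L|_W$ is not big.

If $\Omega^1_Y$ were generically ample, some $aL-b\pi^*A$ with $a,b>0$ would have a nonzero section on $W$. As $L+c\pi^*A$ is ample for large $c$, the bundle $L|_W$ would be big, a contradiction.
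\end{ex}

\end{document}
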